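\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\Wf}{W_{\mathrm{far}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\textit{Step #1}}}

\title{The size exponent of a polymer with Coulomb repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study an $N$-step random walk in $\R^d$ whose positions carry equal charges and repel through the Coulomb kernel. We prove that at every temperature its end-to-end distance is $N^{\nu+o(1)}$, where $\nu=1$ for $d=3,4$, $\nu=2/3$ for $d=5$, and $\nu=1/2$ for $d\geq6$. This confirms a prediction made by Pfeuty, Velasco and de Gennes in 1977. For the Riesz kernel $|x|^{-s}$ with $2\le s\le4$ and $s<d-1$, we show that the exponent is $2/s$, both globally and at all mesoscopic scales. We also find the temperature scaling at which the chain ceases to be superdiffusive.
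\end{abstract}

\section{Introduction}

A polyelectrolyte is a flexible chain whose monomers carry charges of one sign. Let $X_N=(x_0,\dots,x_N)$ with $x_i\in\R^d$ and $x_0=0$. Under the reference measure $\QQ_N$, the steps $\xi_i=x_i-x_{i-1}$ are independent and have a common isotropic law, for instance the standard Gaussian. The energy of the chain is
\begin{equation}
\HH(X_N)=\sum_{0\le i<j\le N}g(x_i-x_j),\qquad g(x)=|x|^{-s},
\end{equation}
and $s=d-2$ is the Coulomb case. At inverse temperature $\beta>0$ the chain has law
\begin{equation}\label{gibbs}
d\PP_{N,\beta}=\frac1{Z_{N,\beta}}e^{-\beta\HH}\,d\QQ_N,\qquad Z_{N,\beta}=\int e^{-\beta\HH}\,d\QQ_N .
\end{equation}
The basic problem is to find the exponent $\nu$ for which the chain has size about $N^\nu$.

Flory's method \cite{flory} minimizes $R^2/N+\beta N^2R^{-s}$ over the size $R$. It gives $\nu=3/(s+2)$, which is $3/d$ in the Coulomb case. For $d=3$ this is the rod-like behavior described in \cite{dgpvb}. Pfeuty, Velasco and de Gennes \cite{pvdg} argued by renormalization that Flory's value is wrong in intermediate dimensions, and predicted
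\begin{equation}\label{prediction}
\nu=1\quad(d\le4),\qquad \nu=\frac2{d-2}\quad(4\le d\le6),\qquad \nu=\frac12\quad(d\geq6).
\end{equation}
For a general power $2<s<4$ with $s<d$, the corresponding prediction is $\nu=2/s$. It was obtained from a Gaussian variational approximation in \cite{bmpy}; see also \cite{mp}. These arguments are not proofs.

The rigorous theory of self-repelling chains mostly concerns contact interactions, see \cite{dh}. The lace expansion gives diffusive behavior in five or more dimensions \cite{bs,hs}. For self-avoiding walk in any dimension $d\geq2$, Hammersley and Welsh \cite{hw} bounded the subexponential factor of the partition function by $e^{C\sqrt N}$, and Duminil-Copin and Hammond \cite{dch} proved that the walk is sub-ballistic. Rigorous comparisons of Flory's type bound the size of other self-repelling objects \cite{mn}.

For the model \eqref{gibbs}, a comparison of Flory's type works when $s=1$. So the size exponent for $d=3$ is elementary, and we claim no novelty there. For $s>1$ the free energy is of order $N$ and comes from monomers that are close along the chain. The size is then decided by a much smaller correction. To our knowledge, \eqref{prediction} was open in dimensions $4$, $5$ and $6$, and for $d=5$ neither $\nu>1/2$ nor $\nu<1$ had been proved. We prove \eqref{prediction} for every $d\geq3$ and every $\beta>0$.

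Our approach has a parallel in the work of Padilla-Garza \cite{pg}, who studied Coulomb gases at mesoscopic scales. Energy and entropy scale differently under dilation. This singles out a critical relation between length and temperature, and on each side of it one of the two terms can be neglected. (A related transition for $\beta$-ensembles is studied in \cite{dglp}.) Two of our tools also appear in \cite{pg}: smearing charges over spheres, and bounding a next order partition function with a trial measure.

In a gas, $n$ charges in a window of size $r$ have energy of order $\beta n^2r^{-s}$ and entropy of order $n$. In a chain, a long piece can be moved rigidly at an entropy cost that is only logarithmic. The critical length for $n$ monomers is therefore
\begin{equation}\label{critical}
L_n=(\beta n^2)^{1/s}.
\end{equation}
We show that energy prevails below this length, so that the chain opens up. Above it entropy prevails, and pieces of the chain rotate almost independently. A random rotation of a piece smears each of its charges over a sphere, which is how smearing enters both arguments.

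Other ingredients also have precedents. Unfolding a path across a supporting hyperplane comes from \cite{hw}. Rotating one part of a chain about a monomer is the pivot move \cite{ms}. The martingale in Section \ref{sec:upper} is of the kind introduced by Gordin \cite{gordin}. Lemma \ref{lem:kernel} imitates the fractional superharmonicity of Riesz kernels \cite{landkof}. Apart from textbook facts, everything we need is proved below.

\section{Main definitions and statement of main results}

We first specify the class of chains.

\begin{definition}
A step law on $\R^d$ is \emph{admissible} if it is invariant under $O(d)$, has no atom at $0$, and integrates $e^{c_0|\xi|^2}$ for some $c_0>0$.
\end{definition}

The standard Gaussian is admissible. So is the uniform law on the unit sphere, which gives the freely jointed chain. Throughout, the step law is admissible and
\begin{equation}
d\geq3,\qquad 1\le s<d-1,\qquad 0<\beta\le\beta_0,
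\end{equation}
where $\beta_0$ is fixed and arbitrary. Constants $c,C>0$ may depend on $d$, $s$, $\beta_0$, the step law and the exponents under discussion. They never depend on $N$ or $\beta$. We often drop $\beta$ from the notation, and we write $\EE_N$ for expectation under $\PP_N$.

\begin{definition}
A family of events holds \emph{with overwhelming probability} (w.o.p.) if there are $c,C>0$ such that their $\PP_N$-probability is at least $1-\exp(-N^c)$ for all $N\geq C$.
\end{definition}

\begin{definition}
Let $\diam X_N=\max_{i,j}|x_i-x_j|$. The chain has \emph{size exponent} $\nu$ if $\EE_N|x_N|^2=N^{2\nu+o(1)}$ and, for every $\epsilon>0$,
\begin{equation}
\lim_{N\to\infty}\PP_N\left(N^{\nu-\epsilon}\le|x_N|\le\diam X_N\le N^{\nu+\epsilon}\right)=1 .
\end{equation}
\end{definition}

\begin{definition}
For $s>1$, the free energy and the next order partition function are
\begin{equation}
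f=f(\beta)=-\lim_{n\to\infty}\frac1n\log Z_{n,\beta},\qquad K_{N,\beta}=e^{fN}Z_{N,\beta}.
\end{equation}
The limit exists by Lemma \ref{lem:crude}. We set $Z_0=K_0=1$.
\end{definition}

Our first theorem is the prediction \eqref{prediction}.

\begin{theorem}\label{thm:coulomb}
Let $d\geq3$ and $s=d-2$, let the steps be standard Gaussian, and fix $\beta>0$. Then the chain has size exponent
\begin{equation}
\nu=\begin{cases}1&\text{if }d=3,4,\\ 2/3&\text{if }d=5,\\ 1/2&\text{if }d\geq6.\end{cases}
\end{equation}
For $d\le6$ this holds for every admissible step law.
\end{theorem}

It is the case $s=d-2$, $\gamma=0$ of the next statement.

\begin{theorem}\label{thm:main}
Let $1\le s<d-1$ and $\beta=\beta_0N^{-\gamma}$ with $\gamma\geq0$. Put $\gamma^*=2-s/2$.
\begin{itemize}
\item If $s\geq2$ and $\gamma\le\gamma^*$, the chain has size exponent $(2-\gamma)/s$.
\item If $s\geq2$ and $\gamma>\gamma^*$, then $\diam X_N\le N^{1/2+\epsilon}$ w.o.p.\ for every $\epsilon>0$. If in addition the steps are standard Gaussian and $s\le d-2$, the chain has size exponent $1/2$.
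\item If $s<2$ and $\gamma=0$, the chain has size exponent $1$.
\end{itemize}
\end{theorem}

The proof also controls the partition function and all mesoscopic pieces of the chain.

\begin{theorem}\label{thm:meso}
Let $2\le s<d-1$ and $\epsilon>0$. Then
\begin{equation}
1\le K_{N,\beta}\le\exp(CN^\epsilon).
\end{equation}
If moreover $s\le4$ and $\beta=\beta_0$, then w.o.p., for all $0\le i<j\le N$,
\begin{equation}\label{meso}
N^{-\epsilon}(j-i)^{2/s}\le\diam(x_i,\dots,x_j)\le N^{\epsilon}(j-i)^{2/s}.
\end{equation}
\end{theorem}

\begin{remark}
No smallness of $\beta$ is assumed. Theorem \ref{thm:coulomb} disproves the Flory values $3/4$ for $d=4$ and $3/5$ for $d=5$. In any fixed dimension $d\geq5$, every exponent in $(1/2,1)$ occurs for some Riesz kernel.
\end{remark}

\begin{remark}
The hypothesis $s<d-1$ makes $g$ integrable on spheres, and it always holds for the Coulomb kernel. The value $2/s$ is also predicted when $2<s<4$ and $d-1\le s<d$, and we do not treat that range. We do not identify the factors $N^{o(1)}$ either, so logarithmic corrections are beyond our results.
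\end{remark}

\section{Additional definitions}

A \emph{subchain} consists of consecutive monomers. We regard it as a chain by translating its first monomer to $0$. With $L_n$ as in \eqref{critical}, put
\begin{equation}
R_n=\max(\sqrt n,L_n).
\end{equation}

\begin{definition}
The \emph{cut energy} of a chain with $N\geq1$ steps is
\begin{equation}
U(X_N)=\max_{1\le k\le N}\ \beta\sum_{i<k\le j}g(x_i-x_j).
\end{equation}
\end{definition}

The cut energy of a subchain is at most that of the chain.

\begin{definition}
Let $0=T_0<T_1<\dots<T_m=N$. We call $T_1,\dots,T_{m-1}$ the \emph{joints}, and $(x_{T_{j-1}},\dots,x_{T_j})$ the $j$-th \emph{block}. For $\OO=(O_1,\dots,O_{m-1})\in SO(d)^{m-1}$, let $X^{\OO}$ be the chain obtained from $X=X_N$ by multiplying the steps of the $j$-th block by
\begin{equation}
G_j=O_1\cdots O_{j-1},\qquad G_1=I .
\end{equation}
We write $dO$ and $d\OO$ for Haar probability measures.
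\end{definition}

Sort the pairs $i<i'$ according to whether zero, one, or at least two joints lie strictly between $i$ and $i'$. This gives the splitting formula
\begin{equation}\label{split}
\beta\HH(X^\OO)=\beta\sum_{j=1}^m\HH(\text{block }j)+\sum_{j=1}^{m-1}W_j(O_j)+\Wf(\OO).
\end{equation}
The first sum does not depend on $\OO$, the last term is nonnegative, and
\begin{equation}
W_j(O)=\beta\sum_{T_{j-1}\le i<T_j<i'\le T_{j+1}}g\big((x_i-x_{T_j})-O(x_{i'}-x_{T_j})\big).
\end{equation}

\begin{definition}
For an index $k$ and a unit vector $\omega$, let $\Theta_{k,\omega}$ replace each step $\xi_j$ with $j>k$ by $\xi_j-2\langle\xi_j,\omega\rangle\omega$. We call this an \emph{unfolding} of $X$ if $k$ maximizes $\langle x_k,\omega\rangle$.
\end{definition}

Each map $\Theta_{k,\omega}$ preserves $\QQ_N$. It preserves distances on either side of $k$. For $i\le k\le j$ the new positions satisfy
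\begin{equation}\label{unfold}
|x_i'-x_j'|^2=|x_i-x_j|^2+4\langle x_k-x_i,\omega\rangle\langle x_k-x_j,\omega\rangle .
\end{equation}
Hence an unfolding decreases no distance.

\begin{remark}[Notation]
As in \cite{pg}, $\lambda_r$ stands for normalized surface measure on the sphere $\{|x|=r\}$. We put $\lambda_0=\delta_0$. If $O$ has law $dO$, then $Oy$ has law $\lambda_{|y|}$.
\end{remark}

\section{Preliminary results}

The first lemma collects rough bounds.

\begin{lemma}\label{lem:crude}
For $N\geq2$ and $t\geq0$ we have $Z_N\geq e^{-CN\log N}$ and
\begin{equation}\label{kinetic}
\PP_N\Big(\sum_i|\xi_i|^2\geq CN\log N+t\Big)\le e^{-c_0t}.
\end{equation}
If $s>1$, then $f$ exists, $0\le f\le C$, and $0\le\log K_N\le fN$.
\end{lemma}

\begin{proof}
For small $c>0$, the event that every step has first coordinate at least $c$ has $\QQ_N$-probability at least $e^{-CN}$. On this event $\HH\le C\sum_{i<j}(j-i)^{-s}$. Hence $Z_N\geq e^{-CN\log N}$, and $Z_N\geq e^{-CN}$ if $s>1$. Since $\HH\geq0$,
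\[
\EE_N\exp\Big(c_0\sum_i|\xi_i|^2\Big)\le e^{CN}/Z_N,
\]
and Markov's inequality gives \eqref{kinetic}.

Dropping the pairs $i<n<j$ from $\HH$ shows that $Z_{n+n'}\le Z_nZ_{n'}$. By Fekete's lemma, $f$ exists and equals $\sup_n(-\frac1n\log Z_n)$. The remaining claims follow from $e^{-CN}\le Z_N\le1$.
\end{proof}

\begin{remark}\label{rem:moment}
We have $(\diam X_N)^2\le N\sum_i|\xi_i|^2$. Thus $\diam X_N\le CN\sqrt{\log N}$ w.o.p., and $\EE_N(\diam X_N)^4\le CN^5$. To prove that the size exponent is $\nu$, it is therefore enough to show, for every $\epsilon>0$, that $\diam X_N\le N^{\nu+\epsilon}$ w.o.p.\ and $\PP_N(|x_N|<N^{\nu-\epsilon})\to0$. The claim about $\EE_N|x_N|^2$ then follows by Cauchy--Schwarz.
\end{remark}

The next order partition function measures the effect of cutting the chain.

\begin{lemma}\label{lem:cut}
Let $s>1$.
\begin{itemize}
\item[(a)] Divide the monomers into $p+1$ disjoint subchains with $n_0,\dots,n_p\geq0$ steps. Let $J$ be the sum of $\beta g(x_i-x_j)$ over the pairs $i<j$ lying in different subchains. Then $\EE_Ne^J\le e^{fp}\prod_lK_{n_l}$.
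\item[(b)] If $\mathcal A$ is a measurable set of chains with $n$ steps and $0\le k\le N-n$, then
\[
\PP_N\big((x_k,\dots,x_{k+n})\in\mathcal A\big)\le K_kK_nK_{N-k-n}\,\PP_n(\mathcal A).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The steps are independent under $\QQ_N$. In (a) this gives $\EE_Ne^J=Z_N^{-1}\prod_lZ_{n_l}$, where $\sum_ln_l=N-p$. In (b), keep only the internal energies of the three pieces. The probability is then at most $Z_N^{-1}Z_kZ_nZ_{N-k-n}\PP_n(\mathcal A)$. Both claims follow from $K_N\geq1$.
\end{proof}

A bound on the cut energy limits the charge in balls of every radius.

\begin{lemma}\label{lem:ball}
Let $M_k(r)=\#\{i\neq k:|x_i-x_k|\le r\}$. For every chain $X$, every $k$ and every $r>0$,
\begin{equation}
\beta M_k(r)^2\le4(2r)^s\,U(X).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $M=M_k(r)\geq1$. Order the $M+1$ monomers in the ball by index, and cut the chain just after the first $\lfloor(M+1)/2\rfloor$ of them. The cut separates at least $M^2/4$ pairs at distance at most $2r$.
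\end{proof}

We now estimate the terms of \eqref{split}, using the smearing lemmas of Appendix A. Part (b) below says that a joint of small energy cannot be very stiff, whatever the shapes of its two blocks.

\begin{lemma}\label{lem:joint}
Fix a chain with $N\geq2$ steps and a choice of joints.
\begin{itemize}
\item[(a)] If blocks $j$ and $j+1$ have cut energies at most $A\geq1$ and $A'\geq1$, then
\[
\int W_j\,dO\le C\sqrt{AA'}\log(AN).
\]
\item[(b)] There is $C_0=C_0(d,s)$ with the following property. If $\eta>0$, $N$ is large in terms of $\eta$, and blocks $j$ and $j+1$ have cut energies at most $N^\eta$, then the probability measure $\pi_j\propto e^{-W_j}dO$ has density at most $N^{C_0\eta}$.
\item[(c)] Suppose $|x_{T_{j+1}}-x_{T_j}|\geq\rho$ for $1\le j\le m-2$. If $\pi$ is a product of $m-1$ probability measures on $SO(d)$ with densities at most $\Lambda$, then
\[
\int\Wf\,d\pi\le C\Lambda^2(L_N/\rho)^s.
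\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $M(r)$ and $M'(r)$ count the monomers of the two blocks within distance $r$ of $x_{T_j}$, excluding $x_{T_j}$ itself. By \eqref{newton} and the identity $t^{-s}=s\int_t^\infty r^{-s-1}dr$,
\[
\int W_j\,dO\le C\beta\int_0^\infty M(r)M'(r)\,r^{-s-1}dr .
\]
Lemma \ref{lem:ball} gives $\beta M(r)M'(r)\le C\sqrt{AA'}\,r^s$. It also gives $M(r)=0$ for $r^s<2^{-s-2}\beta/A$. So the range $r\le L_N$ contributes at most $C\sqrt{AA'}\log(AN)$. The range $r>L_N$ contributes at most $C$, because $MM'\le N^2$.

(b) Write $W=W_j$ and $\overline W=\int W\,dO$. The function $W$ is lower semicontinuous, so it has a minimizer $O_*$, and $W(O_*)\le\overline W$. Let $p$ be the density of Lemma \ref{lem:kernel} with $\tau=\frac12(1+\overline W)^{-1/\alpha}$. Applying that lemma to each term of $W$, we get
\[
\int W(OO_*)\,p(O)\,dO\le(1+C\tau^\alpha)W(O_*)\le W(O_*)+C .
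\]
By Jensen's inequality,
\[
(\sup p)\int e^{-W}dO\geq\int e^{-W(OO_*)}p(O)\,dO\geq e^{-C}\max e^{-W}.
\]
The density of $\pi_j$ is thus at most $C(1+\overline W)^C$, with $C=C(d,s)$. By (a), $\overline W\le N^{2\eta}$ for large $N$.

(c) Take a pair $i<i'$ counted in $\Wf$, and choose $j$ with $i<T_j<T_{j+1}<i'$. Multiply the positions of $X^\OO$ by $G_{j+1}^{-1}$. The difference between monomers $i'$ and $i$ becomes
\[
(x_{T_{j+1}}-x_{T_j})+O_{j+1}w-O_j^{-1}u,
\]
where $u$ and $w$ do not depend on $O_j$ or $O_{j+1}$. Bound the law of $(O_j,O_{j+1})$ by $\Lambda^2$ times Haar measure and apply \eqref{newton2}. The pair contributes at most $C\Lambda^2\beta\rho^{-s}$, and there are at most $N^2$ pairs.
\end{proof}

We will choose joints that depend on the chain. A \emph{rule} is a measurable choice of joints which assigns the same joints to $X$ and to every $X^\OO$. Given a rule, put
\begin{equation}
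z(X)=\int e^{-\beta\HH(X^\OO)}d\OO,\qquad d\pi_X=z(X)^{-1}e^{-\beta\HH(X^\OO)}d\OO\quad\text{if }z(X)>0 .
\end{equation}

\begin{lemma}\label{lem:resample}
Let $\mathcal G$ be an event invariant under all the maps $X\mapsto X^\OO$. For every event $\mathcal A$,
\begin{equation}
\PP_N(\mathcal A\cap\mathcal G)\le\sup_{X\in\mathcal G,\ z(X)>0}\pi_X\{\OO:X^\OO\in\mathcal A\}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the set of chains to which the rule assigns a given list of joints. For fixed $\OO$, the map $X\mapsto X^\OO$ is a bijection of this set, and it preserves $\QQ_N$. Hence $\int F\,d\QQ_N=\iint F(X^\OO)\,d\OO\,d\QQ_N$ for all $F\geq0$. It follows that $\int z\,d\QQ_N=Z_N$ and
\[
Z_N\,\PP_N(\mathcal A\cap\mathcal G)=\int_{\mathcal G}z(X)\,\pi_X\{\OO:X^\OO\in\mathcal A\}\,d\QQ_N(X). \qedhere
\]
\end{proof}

Both halves of Theorem \ref{thm:main} depend on the following estimate. Its proof, in Section \ref{sec:partition}, does not use Corollary \ref{cor:U} or Section \ref{sec:upper}.

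\begin{proposition}\label{prop:K}
Let $1<s<d-1$ and $a>\max(2-s,0)$. Then $\log K_N\le CN^a$ for all $N$.
\end{proposition}

\begin{corollary}\label{cor:U}
Let $1\le s<d-1$ and $a>\max(2-s,0)$. Then $U(X_N)\le N^a$ w.o.p.
\end{corollary}

\begin{proof}
For $s>1$, combine Lemma \ref{lem:cut}(a) for $p=1$ with Proposition \ref{prop:K} for a slightly smaller exponent. Then apply Markov's inequality and sum over the $N$ cuts. For $s=1$, use $\EE_Ne^{U}\le\EE_Ne^{\beta\HH}=1/Z_N\le e^{CN\log N}$.
\end{proof}

\section{Proof of upper bound}\label{sec:upper}

Let $s\geq2$. Our goal is to show that, for every $b>0$,
\begin{equation}\label{upper}
\diam X_N<N^bR_N\quad\text{w.o.p.}
\end{equation}
If $\beta=\beta_0N^{-\gamma}$, then $R_N$ is of order $N^{(2-\gamma)/s}$ for $\gamma\le\gamma^*$ and of order $N^{1/2}$ otherwise. So \eqref{upper} contains the upper bounds in the first two parts of Theorem \ref{thm:main}.

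The main point is that, above the critical length, the chain spreads no faster than a random walk. Given $\rho>0$, put $T_0=0$. Let $T_j$ be the first $t>T_{j-1}$ with $|x_t-x_{T_{j-1}}|\geq\rho$, or $T_j=N$ if there is none. Let $m=m(\rho)$ be the first index with $T_m=N$. This is a rule, since rotating a block does not change distances inside it.

\begin{lemma}\label{lem:diffusive}
Let $\kappa,\epsilon>0$, and let $\rho\geq N^\kappa R_N$ be deterministic. Then w.o.p.
\begin{equation}
\diam X_N\le N^\epsilon\rho\sqrt{m(\rho)} .
\end{equation}
\end{lemma}

We first deduce \eqref{upper} from the lemma.

\begin{proof}[Proof of Theorem \ref{thm:main}, upper bound]
By Remark \ref{rem:moment}, \eqref{upper} holds for $b=1$. Assume it holds for some $b\in(0,1]$. We will prove it for $b-b^2/8$. This suffices, because the iterates of $b\mapsto b-b^2/8$ tend to $0$.

For $1\le n\le N$ we have
\begin{equation}\label{scaling}
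\frac nN R_N\le R_n\le C\sqrt{\frac nN}\,R_N .
\end{equation}
The first inequality uses $s\geq2$. The second holds with $C=1$ if $s\le4$, and it follows from $L_n\le\beta_0^{1/s}\sqrt n$ if $s>4$.

Take $n=\lceil N^{1-b/4}\rceil$ and $\rho=n^bR_n$. By \eqref{scaling}, $\rho\geq N^{b/2}R_N$. Our assumption is uniform in $\beta$, so it applies to $\PP_{n,\beta}$. By Lemma \ref{lem:cut}(b) and Proposition \ref{prop:K}, the probability that some subchain with $n$ steps has diameter at least $\rho$ is at most $N\exp(CN^a-n^c)$. Here $a>0$ can be chosen after $c$, so w.o.p.\ there is no such subchain.

In that case every block except possibly the last has more than $n$ steps, and $m(\rho)\le2N/n$. Lemma \ref{lem:diffusive} and \eqref{scaling} now give, w.o.p.,
\[
\diam X_N\le N^\epsilon n^bR_n\sqrt{2N/n}\le CN^{\epsilon+b-b^2/4}R_N .
\]
Choose $\epsilon<b^2/8$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diffusive}]
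Choose $\eta>0$ with $2C_0\eta<s\kappa$ and $(C_0+1)\eta<\epsilon$, and put $\Lambda=N^{C_0\eta}$. Let $\mathcal G$ be the event that all blocks have cut energy at most $N^\eta$ and all steps have length at most $\rho$. It is invariant under rotations of the blocks. It holds w.o.p., by Corollary \ref{cor:U} and \eqref{kinetic}. In view of Lemma \ref{lem:resample}, we fix $X\in\mathcal G$ and study $X^\OO$ under $\pi_X$.

\step{1}: Comparison with independent joints.

Let $\pi=\bigotimes_j\pi_j$, with $\pi_j$ as in Lemma \ref{lem:joint}(b). Each factor has density at most $\Lambda$. By Lemma \ref{lem:joint}(c), for large $N$,
\[
\int\Wf\,d\pi\le C\Lambda^2N^{-s\kappa}\le1 .
\]
The splitting formula \eqref{split} and Jensen's inequality give
\begin{equation}\label{dominate}
\frac{d\pi_X}{d\pi}=\frac{e^{-\Wf}}{\int e^{-\Wf}d\pi}\le e .
\end{equation}

\step{2}: Loss of orientation.

Let $B_j=\int O\,d\pi_j(O)$. For unit vectors $u,w$ and $r\le1$, the cap bound \eqref{cap} gives $\pi_j\{|Ou-w|\le r\}\le C\Lambda r^2$. Taking $r^2$ to be a small multiple of $1/\Lambda$, we find
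\[
1-\langle B_ju,w\rangle=\frac12\int|Ou-w|^2d\pi_j\geq\frac c\Lambda .
\]
Hence $\|B_j\|\le1-c/\Lambda$ in operator norm.

\step{3}: Concentration.

Let $\Delta_j=x_{T_j}-x_{T_{j-1}}$. The $j$-th block of $X^\OO$ starts at $S_j=\sum_{l<j}G_l\Delta_l$ and stays within distance $2\rho$ of that point. Define
\[
v_m=\Delta_m,\qquad v_j=\Delta_j+B_jv_{j+1}\quad(1\le j<m).
\]
By Step 2, $|v_j|\le C\Lambda\rho$. The vectors $Y_j=S_j+G_jv_j$ satisfy
\[
Y_{j+1}-Y_j=G_j(O_j-B_j)v_{j+1}.
\]
Under $\pi$ they therefore form a martingale with increments bounded by $C\Lambda\rho$. Apply the maximal Azuma--Hoeffding inequality to each coordinate. For $t\geq1$ we get
\[
\pi\left\{\diam X^\OO>C\Lambda\rho\sqrt m\,t\right\}\le2d\,e^{-t^2}.
\]
Take $t=N^\eta$, and use \eqref{dominate} and Lemma \ref{lem:resample}.
\end{proof}

\section{Proof of Proposition \ref{prop:K}}\label{sec:partition}

Let $1<s<d-1$. For $0<a\le1$, consider the statement
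\begin{equation}\label{hyp}
\log K_n\le Cn^a\quad\text{for all }n\geq1\text{ and }0<\beta\le\beta_0 .
\end{equation}
It is true for $a=1$ by Lemma \ref{lem:crude}. We show that it improves itself whenever $a>\max(2-s,0)$.

The plan is to glue two independent chains. A direct gluing costs about $N^a$ and gains nothing. We therefore insert a third chain between them. It has fewer monomers, but it is stretched enough to keep the other two apart. The next lemma, proved in Appendix B, bounds the cost of the stretching.

\begin{lemma}\label{lem:connector}
Assume \eqref{hyp} for some $a\in(0,1]$. There are $A\geq1$ and $c,C>0$ such that
\begin{equation}\label{typical}
\PP_n(U\le An^a)\geq\frac34\qquad\text{for all }n\geq1,
\end{equation}
and, for all integers $q\geq1$ and $\ell\geq4q$,
\begin{equation}\label{stretched}
\PP_\ell\left(U\le A\ell^a,\ |x_\ell|^s\geq c\beta\ell^{2-a}q^{s+a-2}\right)\geq\exp(-Cq^2\log\ell).
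\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:K}]
Assume \eqref{hyp} with $\max(2-s,0)<a\le1$. Put
\[
\sigma=s+a-2>0,\qquad \delta=\min\left(\frac{a\sigma}{16},\frac12\right),\qquad a'=a-\frac{a\delta}4 .
\]
We will prove \eqref{hyp} with $a'$ in place of $a$. The difference $a-a'$ is a continuous positive function of $a$ on $(\max(2-s,0),1]$. Finitely many repetitions therefore reach any exponent above $\max(2-s,0)$.

\step{1}: The trial measure.

For large $N$, let $q=\lceil N^{a/4}\rceil$ and $\ell=\lceil N^{1-\delta}\rceil$, so that $4q\le\ell\le N$. Let $\mathcal G$ be the event in \eqref{typical} with $n=N$, and let $\mathcal G'$ be the event in \eqref{stretched}. Consider chains with $2N+\ell$ steps and joints $N$ and $N+\ell$. Let $\mu$ be the measure under which the three blocks are independent, with laws
\[
\PP_N(\cdot\mid\mathcal G),\qquad \PP_\ell(\cdot\mid\mathcal G'),\qquad \PP_N(\cdot\mid\mathcal G).
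\]
Write $I$ for $\beta\HH$ minus $\beta$ times the internal energies of the blocks. Restricting the integral that defines $Z_{2N+\ell}$ and using Jensen's inequality, we obtain
\begin{equation}\label{glue}
K_{2N+\ell}\geq K_N^2K_\ell\,\PP_N(\mathcal G)^2\,\PP_\ell(\mathcal G')\exp\Big(-\int I\,d\mu\Big).
\end{equation}

\step{2}: The cost of gluing.

The law of each block is rotation invariant. We may therefore average $I(X^\OO)=W_1+W_2+\Wf$ over $d\OO$ before integrating against $\mu$. Parts (a) and (c) of Lemma \ref{lem:joint}, the latter with $\Lambda=1$, give
\[
\int I\,d\mu\le C(N\ell)^{a/2}\log N+CN^2\ell^{a-2}q^{-\sigma}.
\]
Note that $\beta$ has cancelled in the last term. Our choice of parameters gives
\begin{align*}
(N\ell)^{a/2}\log N&\le CN^{a-a\delta/2}\log N,\\
N^2\ell^{a-2}q^{-\sigma}&\le N^{a+2\delta-a\sigma/4}\le N^{a-2\delta},\\
q^2\log\ell&\le CN^{a/2}\log N .
\end{align*}
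All three quantities are at most $CN^{a'}$. Since $K_\ell\geq1$, it follows from \eqref{glue} and Lemma \ref{lem:connector} that
\begin{equation}\label{doubling}
\log K_N\le\frac12\log K_{2N+\ell}+CN^{a'} .
\end{equation}

\step{3}: Iteration.

Let $N_0=N$ and $N_{j+1}=2N_j+\lceil N_j^{1-\delta}\rceil$. Then $2^jN\le N_j\le C2^jN$, because $\prod_j(1+2^{-j\delta})<\infty$. Applying \eqref{doubling} repeatedly and using $a'<1$, we get
\[
\log K_N\le2^{-j}\log K_{N_j}+C\sum_{i<j}2^{-i}(2^iN)^{a'}\le CN\,\frac{\log K_{N_j}}{N_j}+CN^{a'} .
\]
For fixed $N$ and $\beta$, the first term on the right tends to $0$ as $j\to\infty$, by the definition of $f$. Bounded values of $N$ are covered by Lemma \ref{lem:crude}.
\end{proof}

\section{Proof of lower bound}

Let $s\geq2$. By Remark \ref{rem:moment} and \eqref{upper}, the first two parts of Theorem \ref{thm:main} are reduced to lower bounds on $|x_N|$ in probability.

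\begin{proof}[Proof of Theorem \ref{thm:main}, lower bound]
We treat the two lengths $L_N$ and $\sqrt N$ in turn.

\step{1}: The length $L_N$.

Fix $\epsilon>0$, and choose $\eta>0$ with $\eta<\epsilon/2$ and $C_0\eta<\epsilon$. Let $\rho=N^{-\epsilon/2}L_N$. By Corollary \ref{cor:U}, $U\le N^\eta$ w.o.p. Lemma \ref{lem:ball} with $k=0$ and $r=\max_i|x_i|$ then gives
\[
\max_i|x_i|\geq cN^{-\eta/s}L_N\geq\rho .
\]

To pass to the endpoint, place one joint at the first $T<N$ with $|x_T|\geq\rho$, and no joint if there is no such $T$. This is a rule. Let $\mathcal G$ be the event that there is a joint and both blocks have cut energy at most $N^\eta$. By the previous paragraph, w.o.p.\ either $\mathcal G$ holds or $|x_N|\geq\rho$.

For $X\in\mathcal G$ we have $\pi_X=\pi_1$, which has density at most $N^{C_0\eta}$. The endpoint of $X^O$ has norm $|O^{-1}x_T+x_N-x_T|$. By \eqref{cap} and Lemma \ref{lem:resample},
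\[
\PP_N\left(\mathcal G\cap\{|x_N|<N^{-\epsilon}L_N\}\right)\le CN^{C_0\eta}N^{-(d-1)\epsilon/2}\longrightarrow0 .
\]
Since $L_N=\beta_0^{1/s}N^{(2-\gamma)/s}$, the first part of the theorem is proved.

\step{2}: The length $\sqrt N$.

Suppose the steps are standard Gaussian and $s\le d-2$. Write $x_i=y_i+\frac iNx_N$. Under $\QQ_N$ the bridge $(y_i)$ is independent of $x_N$. So the law of $x_N$ under $\PP_N$ has a density, with respect to its law under $\QQ_N$, proportional to
\[
\psi(x)=\int\exp\Big(-\beta\sum_{i<j}g\big(y_j-y_i+\tfrac{j-i}Nx\big)\Big)\,d\QQ_N .
\]
The kernel $g$ is superharmonic, so the integrand is a bounded continuous subharmonic function of $x$. Hence $\psi$ is subharmonic. It is also radial, and therefore nondecreasing in $|x|$. Chebyshev's association inequality gives
\[
\PP_N(|x_N|\le r)\le\QQ_N(|x_N|\le r)\le C(r/\sqrt N)^d .
\]
Taking $r=N^{1/2-\epsilon}$ completes the second part.
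\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meso}]
The bounds on $K_N$ are Lemma \ref{lem:crude} and Proposition \ref{prop:K}. The lower bound in \eqref{meso} follows from Corollary \ref{cor:U} and Lemma \ref{lem:ball}, applied with $k=i$ and $r=\diam(x_i,\dots,x_j)$.

For the upper bound, assume $\epsilon<1$ and put $n_0=\lceil N^{\epsilon/2}\rceil$. Here $R_n\le Cn^{2/s}$. Combine \eqref{upper} with Lemma \ref{lem:cut}(b) and Proposition \ref{prop:K}, as in Section \ref{sec:upper}. We find that w.o.p.\ every subchain with $n\geq n_0$ steps has diameter at most $Cn^{2/s+\epsilon/2}$. A shorter subchain lies inside one with $n_0$ steps, so its diameter is at most $Cn_0^{1+\epsilon/2}\le N^\epsilon$.
\end{proof}

\section{Proof of statement about regime $s<2$}

Let $1\le s<2$ and $\beta=\beta_0$. The upper bound is in Remark \ref{rem:moment}. For the lower bound, we show that a chain whose two ends are close loses much energy in a single unfolding.

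\begin{proof}[Proof of Theorem \ref{thm:main}, third part]
Fix $0<\eta<(2-s)/8$ and let $h=\max_i|x_i|$. By Corollary \ref{cor:U}, Lemma \ref{lem:ball} and \eqref{kinetic}, w.o.p.
\begin{equation}\label{rod}
N^{1-\eta}\le h\le N^{1+\eta},\qquad \sum_i|\xi_i|^2\le N^{1+\eta}.
\end{equation}
Suppose that \eqref{rod} holds and $|x_N|\le h/10$. Put $n=\lfloor N^{1-3\eta}/100\rfloor$. By Cauchy--Schwarz, $|x_i|\le h/10$ for $i\le n$, and $|x_j|\le h/5$ for $j\geq N-n$.

Fix a finite $\frac1{10}$-net of the unit sphere. There are $\omega$ in the net and an index $k$ such that $\langle x_k,\omega\rangle=\max_i\langle x_i,\omega\rangle\geq0.9h$. Necessarily $n<k<N-n$. For $i\le n$ and $j\geq N-n$, the distance $|x_i-x_j|$ is at most $0.3h$. After the unfolding $\Theta_{k,\omega}$ it is at least $h$, by \eqref{unfold}. No distance decreases, so
\[
\HH-\HH\circ\Theta_{k,\omega}\geq(n+1)^2h^{-s}\geq cN^{2-s-8\eta}.
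\]
For each fixed pair $(k,\omega)$ we have $\EE_N\exp\big(\beta(\HH-\HH\circ\Theta_{k,\omega})\big)=1$, since $\Theta_{k,\omega}$ preserves $\QQ_N$. There are at most $CN$ pairs. Markov's inequality shows that $|x_N|>h/10\geq N^{1-\eta}/10$ w.o.p.
\end{proof}

\section{Appendix A}

This appendix contains the two smearing estimates. Both rest on the elementary cap bound
\begin{equation}\label{cap}
\lambda_r\big(B(x,t)\big)\le C(t/r)^{d-1},\qquad x\in\R^d,\quad r,t>0 .
\end{equation}
Constants in this appendix depend only on $d$ and $s$. For the Coulomb kernel, the first lemma is Newton's theorem, in the form used in \cite[Appendix A]{pg}.

\begin{lemma}
For $x\in\R^d$ and $r,r'\geq0$,
\begin{align}
\int g(x-u)\,d\lambda_r(u)&\le C\max(|x|,r)^{-s},\label{newton}\\
\iint g(x+w-u)\,d\lambda_r(u)\,d\lambda_{r'}(w)&\le Cg(x).\label{newton2}
\end{align}
\end{lemma}

\begin{proof}
If $|x|\geq2r$, then \eqref{newton} is immediate. Otherwise \eqref{cap} bounds the integral by
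\[
C\int_0^\infty\min\big(1,(t/r)^{d-1}\big)\,t^{-s-1}dt\le Cr^{-s},
\]
since $s<d-1$. Applying \eqref{newton} twice gives \eqref{newton2}.
\end{proof}

The second lemma replaces the constant in \eqref{newton} by a factor close to $1$. A small rotation can increase $g(x-Oy)$ on average. We compensate by occasionally using much larger rotations, which separate charges that are close. Let $D=d(d-1)/2$ be the dimension of $SO(d)$.

\begin{lemma}\label{lem:kernel}
There are $\alpha\in(0,1]$ and $C$ with the following property. For every $\tau\in(0,\frac12]$ there is a probability density $p\le C\tau^{-D}$ on $SO(d)$ such that
\begin{equation}
\int g(x-Oy)\,p(O)\,dO\le(1+C\tau^\alpha)\,g(x-y)\qquad\text{for all }x,y\in\R^d .
\end{equation}
\end{lemma}

\begin{proof}
For $0<t\le1$, let $\kappa_t$ be normalized Haar measure on $\{\|O-I\|\le t\}$, where $\|\cdot\|$ is the operator norm. It has density at most $Ct^{-D}$ and is invariant under inversion. By homogeneity we may assume $|y|=1$ and $r=|x-y|>0$. Put
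\[
\phi(t)=r^s\int g(x-Oy)\,d\kappa_t(O).
\]

\step{1}: Rotations of one size.

Each fibre of the map $O\mapsto Oy$ is a coset of a copy of $SO(d-1)$, and has dimension $D-d+1$. It meets the support of $\kappa_t$ in a set of diameter at most $2t$, whose relative measure in the fibre is at most $Ct^{D-d+1}$. So under $\kappa_t$ the point $Oy$ has density at most $Ct^{1-d}$ with respect to $\lambda_1$. By \eqref{cap},
\[
\kappa_t\{|x-Oy|\le u\}\le C(u/t)^{d-1}\qquad(u>0).
\]
As in the previous proof, this gives $\phi(t)\le C(r/t)^s$. In particular there is $A\geq1$ such that
\begin{equation}\label{large}
\phi(t)\le\frac12\qquad\text{for }Ar\le t\le1 .
\end{equation}

Next, the mean of $I-O$ under $\kappa_t$ equals the mean of
\[
\tfrac12(2I-O-O^{-1})=\tfrac12(I-O)^{T}(I-O),
\]
so its norm is at most $t^2/2$. For $t\le r/2$, a second order Taylor expansion of $g$ at $x-y$ yields $\phi(t)\le1+Ct^2/r+Ct^2/r^2$. For $t>r/2$ we already know that $\phi(t)\le C$. Hence there is $C_1\geq1$ such that
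\begin{equation}\label{small}
\phi(t)\le1+\frac{C_1t^2}{\min(r,1)^2}\qquad\text{for }0<t\le1 .
\end{equation}

\step{2}: Mixing the sizes.

Define $B$ by $\log B=2eC_1A^2$, and let $\alpha=1/\log B$. Let $p$ be the density of the mixture of the $\kappa_t$, $\tau\le t\le1$, with weight proportional to $t^{-1-\alpha}dt$. Then $p\le C\tau^{-D}$. The total weight is at least $(2\tau)^{-\alpha}\log2$. It is therefore enough to bound
\[
\Phi=\int_\tau^1(\phi(t)-1)\,t^{-1-\alpha}dt
\]
from above by a constant.

If $ABr\geq1$, then \eqref{small} gives $\Phi\le C_1(AB)^2$. If $Ar\le\tau$, then \eqref{large} gives $\Phi\le0$. In the remaining case, $\tau<Ar<ABr<1$. We use \eqref{small} below $Ar$ and \eqref{large} above it:
\[
\Phi\le C_1A^2(Ar)^{-\alpha}-\frac12\int_{Ar}^{ABr}t^{-1-\alpha}dt\le(Ar)^{-\alpha}\Big(C_1A^2-\frac{\log B}{2e}\Big)=0. \qedhere
\]
\end{proof}

\section{Appendix B}

Here we construct the stretched chains of Lemma \ref{lem:connector}. A typical chain has too little energy to fit in a short thin tube. Some monomer is therefore far from the segment joining the two ends, and an unfolding moves the ends apart by a definite amount.

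\begin{proof}[Proof of Lemma \ref{lem:connector}]
We assume \eqref{hyp} throughout.

\step{1}: Typical chains.

By Lemma \ref{lem:cut}(a) and a union bound over the cuts,
\[
\PP_n(U>An^a)\le n\exp(Cn^a-An^a).
\]
This gives \eqref{typical} for large $A$.

Divide the $\ell+1$ monomers into $4q$ disjoint subchains whose sizes differ by at most one. Each has at most $(\ell+1)/(2q)$ monomers. Let $J$ be the energy between different subchains, as in Lemma \ref{lem:cut}(a). Then $\EE_\ell e^J\le\exp(Cq(\ell/q)^a)$. For a large constant $A_1$, the event
\[
\mathcal G=\left\{U\le A\ell^a,\ J\le A_1q(\ell/q)^a\right\}
\]
therefore has $\PP_\ell$-probability at least $1/2$. An unfolding of a chain in $\mathcal G$ is again in $\mathcal G$, and it does not increase $\HH$.

\step{2}: Chains in $\mathcal G$ do not fit in a tube.

Define $h>0$ by
\begin{equation}\label{width}
\beta\,\frac{\ell^2}{4q}\,(3h)^{-s}=2A_1q(\ell/q)^a .
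\end{equation}
Then $(qh)^s=c\beta\ell^{2-a}q^{s+a-2}$ for a constant $c>0$. Let $X\in\mathcal G$ with $|x_\ell|<qh$. We claim that some monomer is at distance more than $h$ from the segment $[x_0,x_\ell]$.

Suppose not. Cut the segment into $q$ equal parts, and assign each monomer to a part within distance $h$ of it. This sorts the monomers into $q$ classes of diameter at most $3h$. By Cauchy--Schwarz, at least $(\ell+1)^2/q$ ordered pairs, counting diagonal ones, lie in a common class. At most $(\ell+1)^2/(2q)$ ordered pairs lie in a common subchain. So at least $\ell^2/(4q)$ unordered pairs at distance at most $3h$ contribute to $J$. By \eqref{width}, this contradicts $X\in\mathcal G$.

\step{3}: One unfolding.

Fix a $\frac1{4q}$-net $\mathcal N$ of the unit sphere with at most $Cq^{d-1}$ points. Let $X$ be as in Step 2, and let $x_j$ be at distance $h'>h$ from the segment. Let $\omega^*$ be the unit vector pointing to $x_j$ from the nearest point of the segment. For $i\in\{0,\ell\}$ we have
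\[
\langle x_j-x_i,\omega^*\rangle\geq h',\qquad |x_j-x_i|\le h'+qh\le2qh' .
\]
Choose $\omega\in\mathcal N$ within $\frac1{4q}$ of $\omega^*$, and let $k$ maximize $\langle x_k,\omega\rangle$. Then $\langle x_k-x_i,\omega\rangle\geq h/2$ for $i\in\{0,\ell\}$. By \eqref{unfold}, the unfolding $\Theta_{k,\omega}$ increases $|x_\ell|^2$ by at least $h^2$.

\step{4}: Counting.

By Step 3, at most $q^2$ unfoldings take any $X\in\mathcal G$ into
\[
\mathcal G'=\mathcal G\cap\{|x_\ell|\geq qh\}.
\]
Let $\mathcal T$ be the set of compositions of at most $q^2$ maps $\Theta_{k,\omega}$ with $\omega\in\mathcal N$, including the identity. It has at most $\exp(Cq^2\log\ell)$ elements, and each of them preserves $\QQ_\ell$. We have shown that
\[
\mathbf 1_{\mathcal G}\,e^{-\beta\HH}\le\sum_{\Theta\in\mathcal T}\big(\mathbf 1_{\mathcal G'}\,e^{-\beta\HH}\big)\circ\Theta .
\]
Integrating against $\QQ_\ell$ gives $\frac12\le\PP_\ell(\mathcal G)\le|\mathcal T|\,\PP_\ell(\mathcal G')$, which implies \eqref{stretched}.
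\end{proof}

\end{document}
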